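\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}

\begin{document}
\title[Moser--Trudinger equations]{On Moser--Trudinger Equations in Arbitrary Dimension: Energy Quantization without a Sign Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35B44, 35B33, 35J92}
\keywords{Moser--Trudinger inequality, $n$-Laplacian, sign-changing solutions, energy quantization, Pohozaev identity}

\begin{abstract}
For solutions with bounded energy of $n$-Laplace equations of critical exponential growth on a bounded domain in $\R^n$, $n\ge2$, we prove: (i) The energy lost in the weak limit is an integer multiple of $n^{n-1}|\mathbb S^{n-1}|$. The solutions may change sign. (ii) For critical points of the Moser--Trudinger functional, the weak limit vanishes at every blowup point. (iii) If positive critical points blow up, the weak limit vanishes identically, so they form a compact set away from the quantized levels. For positive solutions in dimension two, (i) is due to Druet and (iii) to Druet and Thizy.
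\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a smooth bounded domain, let $h\in C^1(\bar\Omega)$ be positive, and put
$$q=\frac n{n-1},\qquad \omega=|\mathbb S^{n-1}|,\qquad \Lambda_n=n^{n-1}\omega .$$
Moser's inequality \cite{moser} says that $\int_\Omega he^{|u|^q}$ is bounded on the set of $u\in W^{1,n}_0(\Omega)$ with $\int_\Omega|\nabla u|^n\le\beta$ exactly when $\beta\le\Lambda_n$. The critical points of this functional under the constraint $\int_\Omega|\nabla u|^n=\beta$ solve
\begin{equation}\label{model}
-\Delta_nu=\lambda h|u|^{q-2}ue^{|u|^q}\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
where $\Delta_nu=\dv(|\nabla u|^{n-2}\nabla u)$ and $\lambda>0$. More generally we study
\begin{equation}\label{eq}
-\Delta_nu=\lambda hf(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
Here $f$ is continuous. For large $|t|$ it is $C^1$ with $tf(t)>0$, and
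\begin{equation}\label{growth}
\lim_{|t|\to\infty}\frac{tf'(t)}{|t|^qf(t)}=q .
\end{equation}
Examples are $f(t)=|t|^{a-1}t\,e^{|t|^q+c|t|^b}$ with $a>0$, $c\in\R$ and $0<b<q$.

The basic compactness question for \eqref{eq} is whether a sequence of solutions can lose energy only in multiples of $\Lambda_n$. It goes back to Adimurthi and Struwe \cite{as}. For Palais--Smale sequences the answer is negative \cite{ct}. For positive solutions and $n=2$ it was answered affirmatively by Druet \cite{druet}. See also \cite{lrs}, and \cite{ms} for positive solutions of polyharmonic equations. Druet and Thizy \cite{dt} then showed that, in the plane, positive solutions of \eqref{model} which blow up have weak limit zero. Compactness results of this type underlie the existence theory in \cite{dmmt}.

As far as we know, the question has remained open in two cases. The first is that of sign-changing solutions, already for $n=2$. Radial ones were analyzed by Naimen \cite{naimen}. The constructions in \cite{gmnp,mtv} show that in general the weak limit can be nonzero and the bubbles can cluster. The second case is $n\ge3$, already for positive solutions, where Adimurthi and Yang \cite{ay} obtained an energy inequality. Our first theorem settles both cases.

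\begin{thm}\label{thm1}
Let $u_k\in W^{1,n}_0(\Omega)$ be weak solutions of \eqref{eq} with $\lambda=\lambda_k$, such that
\begin{equation}\label{bound}
0<\lambda_k\le C,\qquad \int_\Omega|\nabla u_k|^n\le C .
\end{equation}
Along a subsequence, $\lambda_k\to\lambda_0$ and $u_k$ converges weakly to a solution $u_0$ of \eqref{eq} with $\lambda=\lambda_0$. Moreover there are $N\ge0$ points $z_1,\dots,z_N\in\bar\Omega$, not necessarily distinct, such that
$$|\nabla u_k|^ndx\rightharpoonup|\nabla u_0|^ndx+\Lambda_n\sum_{j=1}^N\delta_{z_j}$$
as measures on $\bar\Omega$. In particular
$$\lim_{k\to\infty}\int_\Omega|\nabla u_k|^n=\int_\Omega|\nabla u_0|^n+N\Lambda_n .$$
If $N=0$, then $u_k\to u_0$ in $C^1(\bar\Omega)$.
\end{thm}

For the Euler--Lagrange equation \eqref{model} the weak limit restricts the blowup points $z_j$.

\begin{thm}\label{thm2}
If the functions $u_k$ in Theorem \ref{thm1} solve \eqref{model}, then $u_0(z_j)=0$ for every $j$.
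\end{thm}

\begin{thm}\label{thm3}
If the functions $u_k$ in Theorem \ref{thm1} are positive solutions of \eqref{model} and $N\ge1$, then $u_0\equiv0$. Hence $\int_\Omega|\nabla u_k|^n\to N\Lambda_n$.
\end{thm}

\begin{cor}\label{cor}
Let $K$ be a compact subset of $(0,\infty)\setminus\Lambda_n\mathbb N$. The pairs $(\lambda,u)$ that solve \eqref{model} with $u>0$ and $\int_\Omega|\nabla u|^n\in K$ form a compact subset of $(0,\infty)\times C^1(\bar\Omega)$.
\end{cor}

Theorem \ref{thm3} fails for sign-changing solutions \cite{mtv}. Theorems \ref{thm2} and \ref{thm3} fail for some other nonlinearities that satisfy \eqref{growth}, see \cite{mt}.

The plan of the proof comes from the work of Lin, Wei, Yang and Zhang \cite{lwyz} on Toda systems, whose bubbles may also be nested or clustered. At a scale of slow decay, they regard all smaller bubbles as Dirac sources of a Liouville equation on the whole plane. The strengths of the sources lie in a rigid set, and this quantizes the total mass wherever the sources are. At the other scales, the Pohozaev identity keeps the rate of decay away from the borderline value, so no mass is gained.

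In \cite{lwyz} all strengths but one are integers, and the total mass is found by monodromy. For \eqref{eq}, a bubble of height $\gamma'$ acts on a bubble of height $\gamma$ as a source proportional to $\gamma/\gamma'$, which a priori is any real number. Our main new step is to integrate the Pohozaev identity over all smaller scales at once. This shows that near each source the limit behaves like $-\theta\log|y|$ with
\begin{equation}\label{theta}
|\theta|^n=nq\,|\theta|^{n-2}\theta,\qquad\text{that is,}\qquad \theta\in\{0,nq\}.
\end{equation}
The argument uses no sign condition, Green function or monodromy, which is why it works in every dimension.

Several other devices are borrowed. The selection of points is as in \cite{druet,lwyz}. Comparison with spherical means goes back to Sacks and Uhlenbeck \cite{su}, and Pohozaev identities were integrated along the necks of $\alpha$-harmonic maps by Li and Wang \cite{lw}. Estimates for $u^2$ are used in \cite{ms}, and truncation at a fraction of the height of a bubble in \cite{ad}.

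In Section 2 we compute the total mass for a singular $n$-Liouville equation. Section 3 carries out the selection process, and Section 4 contains the two lemmas behind \eqref{theta}. In Section 5 we evaluate the mass at all scales and prove Theorem \ref{thm1}. The remaining results are proved in Section 6.

\section{Total mass for the $n$-Liouville equation}

On a sphere with outer normal $\nu$ and tangential gradient $\nabla_\tau$ we write
$$P(v)=|\nabla v|^{n-2}(\partial_\nu v)^2-\tfrac1n|\nabla v|^n=\tfrac1q|\nabla v|^n-|\nabla v|^{n-2}|\nabla_\tau v|^2 .$$
We shall use the elementary inequalities, for $\xi,\zeta\in\R^n$,
\begin{equation}\label{mono}
(|\xi|^{n-2}\xi-|\zeta|^{n-2}\zeta)\cdot(\xi-\zeta)\ge\tfrac12(|\xi|^{n-2}+|\zeta|^{n-2})|\xi-\zeta|^2\ge c|\xi-\zeta|^n .
\end{equation}

\begin{lem}\label{angular}
(a) Let $A=\{\rho_1<|x-p|<\rho_2\}$ with $\rho_1\ge0$. Let $v\in C^1(\bar A)$ solve $-\Delta_nv=g\in C(\bar A)$, and let $\bar v$ be its mean over the spheres centered at $p$. Then
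$$\frac12\int_A(|\nabla v|^{n-2}+|\nabla\bar v|^{n-2})|\nabla(v-\bar v)|^2\le\int_A|g||v-\bar v|+\int_{\partial A}|\nabla v|^{n-1}|v-\bar v| .$$
(b) If $\Delta_nv=0$ and $|\nabla v|\le C/|x-p|$ in $\R^n\setminus\{p\}$, then $v=c-\theta\log|x-p|$ for some constants $c,\theta$.
\end{lem}

\begin{proof}
(a) The integral of $|\nabla\bar v|^{n-2}\nabla\bar v\cdot\nabla(v-\bar v)$ over each sphere is zero. Multiply the equation by $v-\bar v$, integrate, and use \eqref{mono}.

(b) The function $v-\bar v$ is bounded, so the boundary terms in (a) are bounded and $\nabla(v-\bar v)\in L^n(\R^n)$. By the Poincar\'e inequality on spheres, the mean of $|v-\bar v|$ over $\partial B(p,\rho)$ tends to zero along a sequence $\rho\to0$ and along a sequence $\rho\to\infty$. Now (a) gives $v=\bar v$. Radial $n$-harmonic functions have the stated form.
\end{proof}

Given a finite set $S$, we call a ball $B(p,r)$ \emph{admissible for $S$} if $p\in S$ and no point of $S$ has distance from $p$ in $[r/4,4r]$.

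\begin{thm}\label{mass}
Let $S\subset\R^n$ be finite and nonempty, let $\kappa\ge0$, and let $v\in C^1(\R^n\setminus S)$ satisfy
$$-\Delta_nv=\kappa e^v\ \text{ in }\R^n\setminus S,\qquad \int_{\R^n}\kappa e^v<\infty,\qquad |\nabla v|\le \frac C{\dist(\cdot,S)} .$$
Suppose that for every ball $B=B(p,R)$ admissible for $S$,
\begin{equation}\label{PI}
R\int_{\partial B}\big(P(v)+\kappa e^v\big)=-n\int_{\partial B}|\nabla v|^{n-2}\partial_\nu v .
\end{equation}
(a) If $\kappa=0$ and $S=\{p\}$, then $v=c-\theta\log|y-p|$ with $\theta\in\{0,nq\}$.

\noindent(b) If $\kappa>0$, then $\int_{\R^n}\kappa e^v=q^{n-1}\Lambda_n$.
\end{thm}

\begin{proof}
For $v=c-\theta\log|y-p|$ and $\kappa=0$, identity \eqref{PI} is \eqref{theta}. So (a) follows from Lemma \ref{angular}(b).

For (b), fix $p\in S$ and let either $R\to0$ or $R\to\infty$. The gradient bound and the integrability of $e^v$ give $R^ne^{v(p+Ry)}\to0$ locally uniformly for $y\ne0$. By interior $C^{1,\alpha}$ estimates (see \eqref{reg} below) and Lemma \ref{angular}(b), the functions $v(p+Ry)$, minus constants, converge along subsequences in $C^1_{loc}(\R^n\setminus\{0\})$ to some $-\theta\log|y|$. Passing to the limit in \eqref{PI} gives $\theta\in\{0,nq\}$.

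The flux $-\int_{\partial B(p,R)}|\nabla v|^{n-2}\partial_\nu v$ has a limit, because $e^v\in L^1$. This limit equals $\omega\theta^{n-1}$, so $\theta$ does not depend on the subsequence. It follows that $v=-(\theta+o(1))\log|y-p|$.

When $R\to0$, the value $\theta=nq>n$ contradicts $e^v\in L^1$. So the limiting flux at each point of $S$ is zero, and the flux at infinity equals $\int\kappa e^v>0$. It must then be $\omega(nq)^{n-1}=q^{n-1}\Lambda_n$.
\end{proof}

\section{A selection process and Harnack type estimates}

From now on $u_k$ is as in Theorem \ref{thm1}. We pass to subsequences freely and often drop the index $k$. Constants do not depend on $k$. Let $F$ be a primitive of $f$, and set
$$w=|u|^q,\qquad E=\lambda h\,uf(u),\qquad \Phi=\lambda hF(u).$$
We extend $u$, $w$ and $E$ by zero outside $\Omega$. Since $\int E=\int|\nabla u|^n$ and $E\ge-C$, both $E$ and $\lambda f(u)$ are bounded in $L^1(\Omega)$. By \eqref{growth} and l'H\^opital's rule, as $|t|\to\infty$,
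\begin{equation}\label{asym}
\log|f(t)|\sim|t|^q,\qquad tf(t)\sim q|t|^qF(t),\qquad \frac1{f(t)}f\Big(t+\frac v{q|t|^{q-2}t}\Big)\to e^v,
\end{equation}
the last one locally uniformly in $v$.

We recall two standard facts. For a ball $B$ put $\osc_n(u,B)=\inf_c\big(|B|^{-1}\int_B|u-c|^n\big)^{1/n}$.

\smallskip
\emph{Regularity} \cite{serrin,dib,lieb}. By Moser's inequality $f(u)\in L^p$ for all $p<\infty$, so $u$ is bounded and lies in $C^{1,\alpha}(\bar\Omega)$. For $x\in\bar\Omega$, $r\le\operatorname{diam}\Omega$ and $B=B(x,r)$,
\begin{equation}\label{reg}
r\sup_{B(x,r/2)\cap\Omega}|\nabla u|\le C\osc_n(u,B)+C\Big(r^n\sup_{B\cap\Omega}|\Delta_nu|\Big)^{1/(n-1)} .
\end{equation}
The scaled $C^\alpha$ seminorm of $\nabla u$ satisfies the same bound. These are the interior and boundary estimates after scaling. Near the boundary, $u$ vanishes on a fixed fraction of $B$, so $\osc_n$ controls its $L^n$ mean. The interior version needs no boundary condition.

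\smallskip
\emph{Pohozaev identity} (see \cite{dms} for $C^1$ solutions). In the sense of distributions,
\begin{equation}\label{stress}
\dv\Big(|\nabla u|^{n-2}\nabla u\otimes\nabla u-\tfrac1n|\nabla u|^nI+\Phi I\Big)=\Phi\nabla\log h .
\end{equation}
In particular, if $\bar B(p,\rho)\subset\Omega$, then
\begin{equation}\label{poho}
\rho\int_{\partial B(p,\rho)}\big(P(u)+\Phi\big)=\int_{B(p,\rho)}\big(n+(x-p)\cdot\nabla\log h\big)\Phi .
\end{equation}

\begin{lem}\label{bmo}
Let $B$ be a ball and $\psi\in W^{1,n}(B)$. If $\int_{\{t_1<\psi<t_2\}}|\nabla\psi|^n\le K^{n-1}(t_2-t_1)$ for all $t_1<t_2$, then $\osc_n(\psi,B)\le C(n)K$.
\end{lem}

\begin{proof}
We may assume that $K=1$, that $B$ is the unit ball, and that $\psi$ has median zero. By the Sobolev--Poincar\'e inequality, the truncation of $\psi$ at $\pm t$ has $L^p$ norm at most $C_pt^{1/n}$. Hence $|\{|\psi|\ge t\}|\le C_pt^{-p/q}$. Take $p>nq$.
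\end{proof}

\begin{lem}\label{grad}
Let $x\in\bar\Omega$ and $r\le\operatorname{diam}\Omega$. If $|E|\le Ar^{-n}$ in $B(x,r)$, then
$$r\,(1+|u(x)|^{q-1})\,|\nabla u(x)|\le C(A).$$
\end{lem}

\begin{proof}
We have $|\Delta_nu|\le C+|E|$, and $\osc_n(u,B(x,r))\le C$ by \eqref{bound}. So \eqref{reg} gives $r|\nabla u|\le C_1$ in $B'=B(x,r/2)$. This proves the lemma if $\gamma=|u(x)|\le 2C_1$. Otherwise $B'\subset\Omega$, and in $B'$ the function $u$ has one sign and $\gamma/2\le|u|\le2\gamma$.

Test \eqref{eq} with $u\min\{(w-t_1)^+,t_2-t_1\}$. Since $|\nabla w|^n=q^nw|\nabla u|^n$, we get
$$\int_{\{t_1<w<t_2\}}|\nabla w|^n\le q^{n-1}(t_2-t_1)\int_\Omega|E| .$$
By Lemma \ref{bmo}, $\osc_n(w,B')\le C$, and therefore $\osc_n(u,B')\le C\gamma^{1-q}$. Also $r^n|\Delta_nu|\le2A/\gamma$ in $B'$. As $1/(n-1)=q-1$, estimate \eqref{reg} on $B'$ gives $r|\nabla u(x)|\le C\gamma^{1-q}$.
\end{proof}

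\begin{prop}\label{select}
There are sets $\Sigma_k\subset\bar\Omega$, with a fixed number $m\ge1$ of points, such that $d=\dist(\cdot,\Sigma_k)$ satisfies
\begin{equation}\label{harnack}
d^n|E|\le C,\qquad d\,(1+|u|^{q-1})|\nabla u|\le C .
\end{equation}
For points $x_k\in\Omega\setminus\Sigma_k$ the following hold.
\begin{enumerate}
\item If $|u_k(x_k)|\to\infty$, then $d(x_k)/\dist(x_k,\partial\Omega)\to0$.
\item If $d(x_k)/\dist(x_k,\partial\Omega)\to0$, then $d(x_k)|\nabla u_k(x_k)|\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with one fixed point of $\partial\Omega$. Suppose that $\max d^n|E|\to\infty$ for the current set, and let the maximum be attained at $p_k$. Put $l_k=|E(p_k)|^{-1/n}$. Then $l_k=o(d(p_k))$, $|u(p_k)|\to\infty$, and $|E|\le2^nl_k^{-n}$ in $B(p_k,d(p_k)/2)$. Lemma \ref{grad} and \eqref{growth} give $|\nabla\log E|\le C/l_k$ in $B(p_k,l_k)$. So the integral of $E$ over this ball is at least a fixed $\varepsilon_0>0$. Add $p_k$ to $\Sigma_k$.

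For the enlarged set, $d^n|E|$ is bounded on $B(p_k,Rl_k)$ for each fixed $R$. A point $p_k'$ chosen later, with scale $l_k'$, therefore satisfies $|p_k'-p_k|\gg l_k+l_k'$. Thus the balls are disjoint and the process stops. This proves the first estimate in \eqref{harnack}. The second is Lemma \ref{grad} with $r=d/2$.

If the conclusion of (1) fails, then along a subsequence $x_k$ can be joined to $\R^n\setminus\Omega$ by a path of length $O(d(x_k))$ on which $d\ge c\,d(x_k)$. By \eqref{harnack}, $u_k(x_k)$ is then bounded.

For (2), let $\rho=d(x_k)$ and $\tilde u_k(y)=u_k(x_k+\rho y)-u_k(x_k)$. Let $S$ be the set of finite limits of the points of $(\Sigma_k-x_k)/\rho$. For every $K>0$ we have $|\Delta_n\tilde u_k|\le C_K\rho^n+\rho^n|E|/K$. So $\tilde u_k$ converges in $C^1_{loc}(\R^n\setminus S)$ to an $n$-harmonic function $\tilde u$ with $\nabla\tilde u\in L^n$. Test its equation with $\chi\arctan\tilde u$, where $\chi\in C_c^\infty(\R^n\setminus S)$ are logarithmic cutoff functions with $\chi\to1$ and $\|\nabla\chi\|_n\to0$. This shows that $\tilde u$ is constant.
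\end{proof}

Set
$$L(r)=\log\frac1{\lambda r^n}.$$
By \eqref{asym} and \eqref{harnack}, $w\le(1+o(1))L(d)$ as $d\to0$, uniformly in $k$. On the other hand, \eqref{asym} shows that for $0<\varepsilon<1/2$,
\begin{equation}\label{low}
|E|+L(d)|\Phi|\le C_\varepsilon\, d^{\,n\varepsilon/2-n}\qquad\text{where }w<(1-\varepsilon)L(d).
\end{equation}
Where $w\ge(1-\varepsilon)L(d)$, we have $|E-qL(d)\Phi|\le(2\varepsilon+o(1))E$ as $d\to0$. Since $\varepsilon$ is arbitrary, any balls $B_k\subset\Omega$ with centers in $\Sigma_k$ and radii tending to zero satisfy
\begin{equation}\label{EL}
\int_{B_k}|E-qL(d)\Phi|\to0,\qquad \int_{B_k}L(d)|\Phi|\le C,\qquad\int_{B_k}|\Phi|\to0 .
\end{equation}

\begin{Def}
Let $x_k\in\Omega\setminus\Sigma_k$ and $d(x_k)\to0$. The sequence $x_k$ is \emph{saturated} if $w(x_k)/L(d(x_k))\to1$. It has \emph{slow decay} if $d(x_k)^n|E(x_k)|\ge c>0$.
\end{Def}

By \eqref{asym}, a sequence with slow decay is saturated.

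\section{Two lemmas on the Pohozaev identity}

The first lemma expresses the Dirichlet energy of a ball through $\Phi$. It holds for any arrangement of the points of $\Sigma_k$ inside the ball.

\begin{lem}\label{lem1}
Let $B$ be a ball of radius $r$, admissible for $\Sigma_k$, with $\bar B\subset\Omega$. If $d|\nabla u|\le\eta$ in $B$, then
$$\Big|\int_B|\nabla u|^n-nq\int_B\Phi\log\frac rd\Big|\le C\Big(\eta^n+\eta\int_B\lambda|f(u)|+\int_B|\Phi|\Big).$$
\end{lem}

\begin{proof}
Let $\Sigma'=\Sigma_k\cap B$. In $B$ we have $d=\dist(\cdot,\Sigma')\le r$. Call $\rho\in(0,r/4)$ \emph{regular} if no distance between two points of $\Sigma'$ lies in $[\rho/4,4\rho]$. The regular radii form at most $m^2$ open intervals, and two such intervals are separated by a factor of at least $16$. The remaining radii in $(0,r)$ have $d\rho/\rho$-measure at most $C(m)$.

On a regular interval $I$, the relation $|p-p'|<\rho/4$ is an equivalence relation on $\Sigma'$, and it does not depend on $\rho\in I$. Choose one point $p$ in each class, and call $A=\{x:|x-p|\in I\}$ a \emph{neck}. On $A$ we have
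$$\tfrac34|x-p|\le d(x)\le|x-p| .$$
Hence necks of different intervals are disjoint. So are different necks of one interval $I$, since their centers are at least $4\sup I$ apart. All necks lie in $B$.

If $[d(x),2d(x)]$ is contained in a regular interval, then $x$ lies in a neck. So on the rest of $B$, the function $d$ takes values in a set of bounded $d\rho/\rho$-measure. The integral of $d^{-n}$ over that part is bounded, and
\begin{equation}\label{a1}
\int_B|\nabla u|^n=\sum_A\int_A|\nabla u|^n+O(\eta^n).
\end{equation}
On a neck $|u-\bar u|\le C\eta$, so Lemma \ref{angular}(a) gives
\begin{equation}\label{a2}
\int_A|\nabla u|^{n-2}|\nabla_\tau u|^2\le C\eta\int_B\lambda|f(u)|+C\eta^n .
\end{equation}

Now divide \eqref{poho} by $\rho$, integrate over $\rho\in I$, and sum over the necks. We obtain
\begin{equation}\label{a3}
\sum_A\int_AP(u)=n\int_B\ell\,\Phi+O\Big(\int_B|\Phi|\Big),\qquad \ell(x)=\sum_A\int_I\mathbf 1_{\{|x-p|<\rho\}}\frac{d\rho}\rho .
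\end{equation}
For a regular $\rho$ the balls $B(p,\rho)$ are disjoint. A point $x$ lies in one of them if $\rho\ge2d(x)$, and in none if $\rho\le d(x)$. Therefore $\ell=\log(r/d)+O(1)$. The lemma follows from \eqref{a1}--\eqref{a3} and the second formula for $P$.
\end{proof}

The second lemma says that every limit along a saturated sequence obeys the Pohozaev identity of a solution without sources.

\begin{lem}\label{lem2}
Let $x_k$ be saturated, $\rho=d(x_k)$, $\gamma=u_k(x_k)$, and
$$v_k(y)=q|\gamma|^{q-2}\gamma\,\big(u_k(x_k+\rho y)-\gamma\big).$$
Along a subsequence, let $S$ be the set of finite limits of the points of $(\Sigma_k-x_k)/\rho$, and let $\kappa=q^{n-1}\lim\rho^nE(x_k)$. Then a subsequence of $v_k$ converges in $C^1_{loc}(\R^n\setminus S)$ to a function $v$ that satisfies the hypotheses of Theorem \ref{mass}. Moreover
\begin{equation}\label{Elim}
q^{n-1}\rho^nE(x_k+\rho y)\to\kappa e^{v(y)}\quad\text{locally uniformly in }\R^n\setminus S.
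\end{equation}
\end{lem}

\begin{proof}
We have $|\gamma|\to\infty$, so the rescaled domains exhaust $\R^n$ by Proposition \ref{select}(1). On compact subsets of $\R^n\setminus S$, estimate \eqref{harnack} gives $u/\gamma\to1$ and $\limsup|\nabla v_k|\le C/\dist(\cdot,S)$. Since $(q-1)(n-1)=1$,
$$-\Delta_nv_k=q^{n-1}\rho^n\gamma\lambda hf(u).$$
The convergence of $v_k$, the equation for $v$ and \eqref{Elim} now follow from \eqref{asym} and \eqref{reg}. Fatou's lemma gives $\kappa e^v\in L^1$.

It remains to prove \eqref{PI}. Let $D=B(p,R)$ be admissible for $S$. Choose $p_k\in\Sigma_k$ with $(p_k-x_k)/\rho\to p$, and put $r=R\rho$ and $B=B(p_k,r)$. For large $k$ this ball is admissible for $\Sigma_k$. By Proposition \ref{select}(2), Lemma \ref{lem1} applies with $\eta\to0$. We have $L(d)-n\log(r/d)=L(r)$, so Lemma \ref{lem1} and \eqref{EL} give
$$-\int_{\partial B}u|\nabla u|^{n-2}\partial_\nu u=\int_B\big(E-|\nabla u|^n\big)=qL(r)\int_B\Phi+o(1).$$
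By \eqref{EL}, $rL(r)\int_B|\Phi|\to0$. Thus \eqref{poho} turns this into
$$-n\int_{\partial B}u|\nabla u|^{n-2}\partial_\nu u=qL(r)\,r\int_{\partial B}\big(P(u)+\Phi\big)+o(1).$$
The left side tends to $-nq^{1-n}\int_{\partial D}|\nabla v|^{n-2}\partial_\nu v$. Saturation gives $L(r)\sim|\gamma|^q$. After rescaling, $|\gamma|^q\rho^nP(u)\to q^{-n}P(v)$, and $|\gamma|^q\rho^n\Phi\to q^{-n}\kappa e^v$ by \eqref{asym} and \eqref{Elim}. So the right side tends to $q^{1-n}R\int_{\partial D}(P(v)+\kappa e^v)$. This is \eqref{PI}.
\end{proof}

\section{Local mass and proof of Theorem \ref{thm1}}

\subsection{Mass at the scales of slow decay}
Let $x_k$ have slow decay and put $\rho=d(x_k)$. For $R>1$ define
$$D(R)=\{x:\ |x-x_k|<R\rho,\ d(x)>\rho/R\}.$$
On $D(R)$ we have $u/u(x_k)\to1$. Lemma \ref{lem2} and Theorem \ref{mass}(b) give
\begin{equation}\label{quantum}
\lim_{R\to\infty}\lim_{k\to\infty}\int_{D(R)}E=\Lambda_n .
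\end{equation}

Suppose that sequences $x_1^k,\dots,x_N^k$ with slow decay have been chosen, beginning with $N=0$. Denote their scales by $\rho_j$ and their regions by $D_j(R)$. Put
$$G(R)=\{x\in\R^n:d(x)<1/R\}\setminus\bigcup_{j=1}^ND_j(R),\qquad \tau(R)=\limsup_{k\to\infty}\ \sup_{G(R)}d^n|E| .$$
If $\tau(R)$ does not tend to zero as $R\to\infty$, a diagonal argument gives a further sequence $x_k\in G(R_k)$ with slow decay, where $R_k\to\infty$.

For fixed $R$ and large $k$, its region $D(R)$ is disjoint from every $D_j(R)$. Otherwise $\rho$ and $\rho_j$ would be comparable and $|x_k-x_j^k|=O(\rho_j)$, so that $x_k\in D_j(R')$ for a fixed $R'$. By \eqref{quantum} and the $L^1$ bound on $E$, only finitely many sequences can be added. We may therefore fix $N$ and the $x_j^k$ so that
\begin{equation}\label{tau}
\lim_{R\to\infty}\tau(R)=0 .
\end{equation}

\subsection{Mass in the region of fast decay}

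\begin{prop}\label{fast}
$\displaystyle\lim_{R\to\infty}\limsup_{k\to\infty}\int_{G(R)}|E|=0$.
\end{prop}

\begin{proof}
For $p\in\Sigma_k$ and a unit vector $\zeta$, let $\xi(\rho)=\rho^n|E(p+\rho\zeta)|$. We claim that there is $\varepsilon\in(0,1/2)$ such that, for large $k$,
\begin{equation}\label{slope}
|\rho\,\xi'(\rho)|\ge\tfrac12\xi(\rho)
\end{equation}
whenever $x=p+\rho\zeta$ satisfies the following conditions:
\begin{enumerate}
\item[(i)] $d(x)=\rho<\varepsilon$ and $\xi(\rho)\le\varepsilon$;
\item[(ii)] no point of $\Sigma_k$ has distance from $p$ in $[\varepsilon\rho,\rho/\varepsilon]$;
\item[(iii)] $w(x)\ge(1-\varepsilon)L(\rho)$.
\end{enumerate}
If not, there are counterexamples $x_k$ with $\varepsilon_k\to0$. They form a saturated sequence for which $\kappa=0$ and $S$ is a single point. By Lemma \ref{lem2}, Theorem \ref{mass}(a) and \eqref{growth},
$$\rho\,\xi'(\rho)/\xi(\rho)\to n-\theta\in\{n,-q\}.$$
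This is a contradiction, and the claim is proved.

Fix this $\varepsilon$ and put $b=\min\{n\varepsilon/2,1/4\}$. By \eqref{low} there is $C_2$ such that, under (i), the inequality $\xi(\rho)>C_2\rho^b$ implies (iii).

Let $\sigma=\sup_{G(R)}d^n|E|$. By \eqref{tau} we may assume $\sigma\le\varepsilon$ and $1/R<\varepsilon$. Let $J(p,\zeta)$ be the set of $\rho$ for which $p+\rho\zeta\in G(R)$ and $d(p+\rho\zeta)=\rho$. Then
$$\int_{G(R)}|E|\le\sum_{p\in\Sigma_k}\int_{\mathbb S^{n-1}}\int_{J(p,\zeta)}\xi\,\frac{d\rho}\rho\,d\zeta .$$
The set $G(R)$ is a Boolean combination of a bounded number of balls, and the set of points closest to $p$ is convex. So $J(p,\zeta)$ is a union of intervals whose number is bounded independently of $k$ and $R$. The radii that violate (ii) form at most $m$ intervals of bounded $d\rho/\rho$-measure. They contribute at most $C\sigma$.

Let $J$ be one of the remaining intervals. On a component of $\{\rho\in J:\xi>C_2\rho^b\}$ inequality \eqref{slope} holds. Since $b<1/2$, both $\xi$ and $\xi\rho^{-b}$ are strictly monotone there. Such a component must then reach an end of $J$, so there are at most two of them. On each one, \eqref{slope} gives $\int\xi\,d\rho/\rho\le2\sigma$. The rest of $J$ contributes at most $C_2R^{-b}/b$.

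Altogether $\int_{G(R)}|E|\le C(\sigma+R^{-b})$, and \eqref{tau} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $S_0\subset\bar\Omega$ be the limit of $\Sigma_k$, and let $z_j=\lim x_j^k\in S_0$. By \eqref{harnack} and \eqref{reg}, $u_k\to u_0$ in $C^1_{loc}(\bar\Omega\setminus S_0)$. Points have zero $n$-capacity and $f(u_0)\in L^2$, so $u_0$ solves \eqref{eq} in all of $\Omega$. By \eqref{quantum} and Proposition \ref{fast},
$$E\,dx\rightharpoonup\lambda_0hu_0f(u_0)\,dx+\Lambda_n\sum_j\delta_{z_j}.$$
Test the equations with $\chi u_k$ and $\chi u_0$, where $\chi$ equals $1$ near one point of $S_0$ and $0$ near the others. This shows that the limit of $|\nabla u_k|^ndx$ has the same atoms.

If $N=0$, the convergence is strong in $W^{1,n}_0$. Moser's inequality then bounds $f(u_k)$ in $L^2$. So $u_k$ is bounded in $L^\infty$, and hence in $C^{1,\alpha}(\bar\Omega)$.
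\end{proof}

\section{Proof of Theorem \ref{thm2}, Theorem \ref{thm3} and Corollary \ref{cor}}

In this section $f(t)=|t|^{q-2}te^{|t|^q}$ and $F(t)=e^{|t|^q}/q$, so that $E=qw\Phi$. For the two theorems we may assume $N\ge1$. We may also assume $\lambda_0>0$, since otherwise $u_0=0$.

Let $\Omega'$ be either $\Omega$, or a ball centered at an interior point $z_j$ whose closure lies in $\Omega$ and contains no other point of $S_0$. We number the bubbles so that $|u_k(x_1^k)|$ is smallest among those with $z_j\in\bar\Omega'$. Put
$$\gamma=|u_k(x_1^k)|,\qquad s=\gamma^{1-q},\qquad\text{so that}\qquad s^{n-1}=\gamma^{-1},\quad s^n=\gamma^{-q}.$$
By \eqref{harnack}, $\rho_1\le Ce^{-\gamma^q/n}$, which is smaller than every power of $s$.

\begin{lem}\label{fine}
There are constants $\varepsilon,M>0$ and functions $U_k\to u_0$ in $C^1(\bar\Omega')$ with the following properties. Here $\psi=u_k-U_k$ belongs to $W^{1,n}_0(\Omega')$ and is extended by zero.
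\begin{enumerate}
\item[(a)] $\exp(\min\{|u|,\varepsilon\gamma\}^q)$ is bounded in $L^3(\Omega')$.
\item[(b)] $\int_{\Omega'\cap\{|u|>M\}}|f(u)|\le Cs^{n-1}$.
\item[(c)] For all $t_1<t_2$,
$$\int_{\Omega'\cap\{t_1<\psi<t_2\}}(|\nabla u|+|\nabla U|)^{n-2}|\nabla\psi|^2\le Cs^{n-1}(t_2-t_1).$$
Moreover $\osc_n(\psi,B)\le Cs$ for every ball $B$.
\item[(d)] In $\Omega'$ we have $d|\nabla u|\le C(s+d)$ and $|\psi|\le C(s+s|\log d|+d)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M_0=\|u_0\|_\infty+1$ and $M=M_0+1$. For large $k$ we have $|u|<M_0$ on $\partial\Omega'$ and outside any fixed neighborhood of $S_0$.

(a) Test the equation in $\Omega'$ with $\varphi=\sgn(u)(\min\{|u|,\varepsilon\gamma\}-M_0)^+$. We have $0\le\varphi/u\le1$, and $\varphi/u\le\varepsilon+o(1)$ on each $D_j(R)\cap\Omega'$. By \eqref{quantum} and Proposition \ref{fast},
$$\int_{\Omega'}|\nabla\varphi|^n=\int_{\Omega'}E\,\frac\varphi u\le N\Lambda_n\varepsilon+o(1).$$
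For small $\varepsilon$, Moser's inequality bounds $e^{6|\varphi|^q}$ in $L^1$. This gives (a).

(b) Let $\Omega_l=\Omega'\cap\{|u|>l\}$ and $\mu(l)=\int_{\Omega_l}|f(u)|$. Splitting at $|u|=\varepsilon\gamma$ and using (a), we get
$$\mu(l)\le C_3/\gamma+C|\Omega_l|^{1/2}.$$
In particular $\mu(M_0)\to0$. For $M_0\le l<l'\le M$, test the equation with $\sgn(u)\min\{(|u|-l)^+,l'-l\}$. The embedding $W^{1,n}_0\subset L^{4n}$ gives $(l'-l)^{4n}|\Omega_{l'}|\le C\mu(l)^4$.

If $\mu(M)>2C_3/\gamma$, it follows that $\mu(l')\le C(l'-l)^{-2n}\mu(l)^2$. Iterate along $l_i=M-2^{-i}$. Once $\mu(M_0)$ is small we obtain $\mu(M)=0$, a contradiction.

(c) Let $\hat u$ be the truncation of $u$ at $\pm M$. Solve $-\Delta_nU=\lambda hf(\hat u)$ in $\Omega'$ with $U=u$ on $\partial\Omega'$. The right side is bounded, and the boundary data are bounded in $C^{1,\alpha}$. By \cite{lieb}, $U_k$ is precompact in $C^1(\bar\Omega')$, and by uniqueness its limit is $u_0$. By (b), $\|\Delta_nu-\Delta_nU\|_{L^1(\Omega')}\le Cs^{n-1}$. Test the difference of the two equations with $\int_0^\psi\mathbf 1_{(t_1,t_2)}$. Then (c) follows from \eqref{mono} and Lemma \ref{bmo}.

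(d) Let $x\in\Omega'$ and $|u(x)|>M+1$. By \eqref{harnack}, on a ball $B(x,cd(x))$ we have $|u|>M$ and $|f(u)|\ge c|f(u(x))|$. So (b) gives $d^n|f(u)|\le C(s^{n-1}+d^n)$ throughout $\Omega'$.

Where $d$ is bounded below, (d) is clear. Elsewhere (c) gives $\osc_n(u,B(x,d/2))\le C(s+d)$, and \eqref{reg} yields the gradient bound. By (c), the mean of $\psi$ over a ball changes by $O(s)$ when the radius is doubled. It is $O(s)$ on balls of radius at least $2\operatorname{diam}\Omega$. So the mean over $B(x,d/2)$ is $O(s+s|\log d|)$. With the gradient bound this gives the bound on $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Only interior blowup points need to be considered. Let $\Omega'$ be a ball centered at such a point $z$. Let $p\in\Sigma_k$ be closest to $x_1^k$. By the pigeonhole principle there is $r\in[s^3,s^2]$ such that no point of $\Sigma_k$ has distance from $p$ in $(rs^{1/(2m)},rs^{-1/(2m)})$. For large $k$, the ball $B=B(p,r)$ is admissible and contains $D_1(R)$. We have
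\begin{equation}\label{b1}
cs^n\le\int_B\Phi\le Cs^n .
\end{equation}
The lower bound comes from \eqref{quantum}. For the upper bound, use $\Phi=E/(qw)$ where $|u|\ge\varepsilon\gamma$. By Lemma \ref{fine}(a), the rest of $B$ contributes $O(r^{n/2})$.

Apply Lemma \ref{lem1} with $\eta=Cs$, using Lemma \ref{fine}(b) and (d). With $X=d^ne^w$, we get
$$\int_B\big(E-|\nabla u|^n\big)=q\int_B\Phi\log X+O(s^n\log\gamma).$$
Here $X\le C$ and $\Phi\le CXd^{-n}$. Put $t=\log(1/d)$. Where $X<s^{2n}t^{-4}$, we have $\Phi|\log X|\le Cs^nd^{-n}t^{-2}$, and the integral of this is $O(s^n)$. Elsewhere
$$|\log X|\le C(\log\gamma+\log t)\le C(\log\gamma+s^nt),$$
and $\int_Bt\,\Phi\le C$ by \eqref{EL}. Together with \eqref{b1}, these estimates give
\begin{equation}\label{b2}
-\int_{\partial B}u|\nabla u|^{n-2}\partial_\nu u=\int_B\big(E-|\nabla u|^n\big)=O(s^n\log\gamma)=o(s^{n-1}).
\end{equation}

By Lemma \ref{fine}(d), $u(p+ry)\to u_0(z)$ locally uniformly for $y\neq0$. On such sets the functions $V_k(y)=u(p+ry)/s$ satisfy $|\nabla V_k|\le C/|y|$ and $\Delta_nV_k=O(r^ns^{1-n})\to0$. By Lemma \ref{angular}(b), after subtracting constants they converge in $C^1_{loc}(\R^n\setminus\{0\})$ to some $-\theta\log|y|$. Identity \eqref{poho} on $B$ reads
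$$s^n\Big(\frac\omega q|\theta|^n+o(1)\Big)=(n+o(1))\int_B\Phi ,$$
so $\theta\ne0$ by \eqref{b1}. The left side of \eqref{b2} equals $s^{n-1}\big(\omega|\theta|^{n-2}\theta\,u_0(z)+o(1)\big)$. Hence $u_0(z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We use the strong maximum principle and Hopf's lemma \cite{vaz}: a nonzero, nonnegative $n$-superharmonic $C^1$ function on a domain is positive, and its inner normal derivative is positive at smooth boundary points where it vanishes.

Suppose that $u_0\not\equiv0$. Then $u_0>0$ in $\Omega$, so by Theorem \ref{thm2} all $z_j$ lie on $\partial\Omega$. Take $\Omega'=\Omega$, and let $\mathbf e$ be the inner normal at $z_1$. Then $\nabla u_0(z_1)=a_0\mathbf e$ with $a_0>0$. We shall contradict the component of \eqref{stress} in the direction $\mathbf e$.

Let $\delta=\dist(x_1^k,\partial\Omega)$, $r=\min\{s,\delta\}$ and $a=a_0\lim r/s\ge0$. By Proposition \ref{select}(1), $\rho_1=o(r)$. The domains $H_k=(\Omega-x_1^k)/r$ converge to a set $H$ that contains the unit ball. It is either $\R^n$ or a half-space with inner normal $\mathbf e$, and it is a half-space if $a=0$. Let $S\ni0$ be the set of finite limits of the points of $(\Sigma_k-x_1^k)/r$. Define
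$$V_k(y)=\frac{u(x_1^k+ry)}s,\qquad \tilde\Phi_k(y)=\frac{r^n}{s^n}\Big(\Phi-\frac{\lambda h}q\Big)(x_1^k+ry).$$

By Lemma \ref{fine}(d), $\limsup|\nabla V_k|\le C(1+1/\dist(\cdot,S))$. Also $u(x_1^k+ry)\to0$ locally uniformly off $S$. If $H$ is a half-space, this follows from the boundary condition. Otherwise $r=s$, and it follows from Lemma \ref{fine}(d) and $u_0(z_1)=0$. So $\Delta_nV_k$ and $\tilde\Phi_k$ tend to zero off $S$. After subtracting constants if $H=\R^n$, the functions $V_k$ converge in $C^1_{loc}(\bar H\setminus S)$ to an $n$-harmonic function $V$.

Consider the vector field
$$Y(\xi)=|\xi|^{n-2}(\xi\cdot\mathbf e-a)\,\xi-\tfrac1n(|\xi|^n-a^n)\,\mathbf e .$$
It is homogeneous of degree $n$ in $(\xi,a)$, and it vanishes together with its first derivatives at $\xi=a\mathbf e$. Hence
\begin{equation}\label{c1}
|Y(\xi)|\le C(|\xi|+a)^{n-2}|\xi-a\mathbf e|^2 .
\end{equation}
Apply \eqref{stress} with the primitive $F-1/q$. For $Y_k=Y(\nabla V_k)+\tilde\Phi_k\mathbf e$ it gives
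$$\dv Y_k=-a\Delta_nV_k+O(r\tilde\Phi_k).$$
The function $-\Delta_nV_k$ is nonnegative. By \eqref{quantum}, its integral over any neighborhood of $0$ is at least $\Lambda_n-o(1)$. For $K>M$, Lemma \ref{fine}(b) shows that the integral of $r\tilde\Phi_k$ over a bounded set is at most $C_Ks+CK^{1-q}$. So this integral tends to zero.

On $\partial H_k$, let $\mathbf n$ be the inner normal and $\alpha=\mathbf n\cdot\mathbf e$. Then $\alpha\to1$ on bounded sets. Since $\nabla V_k=|\nabla V_k|\mathbf n$ there, Young's inequality gives
$$Y_k\cdot\mathbf n=\tfrac\alpha q|\nabla V_k|^n-a|\nabla V_k|^{n-1}+\tfrac\alpha na^n\ge\tfrac1n(\alpha-\alpha^{1-n})a^n=o(1).$$

Take $R$ large and let $A_R=H\cap\{R<|y|<2R\}$. Integrate $\dv Y_k$ against a cutoff function that equals $1$ on $B(0,R)$ and vanishes outside $B(0,2R)$. By Fatou's lemma,
\begin{equation}\label{c2}
a\Lambda_n+\int_{\partial H\cap B(0,R)}\Big(\tfrac1q|\nabla V|^n-a|\nabla V|^{n-1}+\tfrac1na^n\Big)\le\frac CR\int_{A_R}|Y(\nabla V)| .
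\end{equation}

Up to constants, $\Psi=V-a\,\mathbf e\cdot y$ is the limit of $\psi(x_1^k+ry)/s$. By \eqref{c1} and Lemma \ref{fine}(c), the right side of \eqref{c2} is at most $CR^{-1}(\sup_{A_R}\Psi-\inf_{A_R}\Psi)$. The functions $\Psi(R\,\cdot)/R$ are uniformly Lipschitz on $A_R/R$. By Lemma \ref{fine}(c), they tend to zero in $L^n$ after subtracting constants. Their oscillation therefore tends to zero, and so does the right side of \eqref{c2} as $R\to\infty$.

Both terms on the left of \eqref{c2} are nonnegative. Hence $a=0$, $H$ is a half-space, and $\nabla V=0$ on $\partial H\setminus S$. But $V$ is nonnegative and vanishes on $\partial H\setminus S$. It is not constant, since its flux through a small sphere around $0$ is at least $\Lambda_n$. This contradicts Hopf's lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A positive solution satisfies $-\Delta_nu\ge c\lambda u^{n-1}$. Picone's inequality \cite{ah} gives $c\lambda\int|\varphi|^n\le\int|\nabla\varphi|^n$ for all $\varphi\in C_c^\infty(\Omega)$, so $\lambda$ is bounded. Thus Theorem \ref{thm1} applies to any sequence in the given set. By Theorem \ref{thm3}, $N=0$, so a subsequence converges in $C^1(\bar\Omega)$. The limit has energy in $K$ and is therefore nonzero. It follows that $\lambda_0>0$ and $u_0>0$.
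\end{proof}

\end{document}
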